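\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\kk}{\Bbbk}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\QSt}{\mathit{QSt}}
\newcommand{\St}{\mathit{St}}
\newcommand{\pt}{\mathrm{pt}}

\title[Steenrod ideals and the Hofer--Zehnder conjecture]{Steenrod Ideals and the Hofer--Zehnder Conjecture for Projective Hypersurfaces}
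\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the homological Hofer--Zehnder conjecture for all smooth complex projective hypersurfaces, and more generally for all smooth complete intersections other than intersections of two or more quadrics. The new cases have non-semisimple quantum cohomology. In place of semisimplicity we use an arithmetic constraint on the kernel of a map that intertwines Steenrod operations. As a consequence, on a hypersurface of degree at least three, every Hamiltonian diffeomorphism whose iterates are all nondegenerate has infinitely many periodic points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Hofer and Zehnder \cite[p.~263]{HZ} conjectured that a Hamiltonian diffeomorphism with more fixed points than the Arnold conjecture requires has infinitely many periodic points. For $S^2$ this is a theorem of Franks \cite{Fr}. With fixed points counted homologically, Shelukhin \cite{Sh22} proved the conjecture for monotone manifolds with semisimple quantum cohomology. His argument was extended to semipositive manifolds by Atallah--Lou \cite{AL} and to toric manifolds by Bai--Xu \cite{BX23}; see also \cite{CGG1} and \cite[Section 1.2]{BSWX}. All of these proofs need some version of quantum cohomology to be semisimple.

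In this paper we prove the conjecture for projective hypersurfaces, where semisimplicity fails as soon as the degree is at least three. Our starting point is Xu's work \cite{Xu} on the equivariant quantum Kirwan map. Xu shows that this map intertwines the Steenrod operations of a classifying space with quantum Steenrod operations. This determines the quantum operations on tautological classes, and it makes the kernel of the map a \emph{Steenrod ideal}. We use both principles, and we apply the second to a map that comes from dynamics.

\subsection{Assumptions and notations}

Let $X\subset\mathbb{CP}^{n+r}$ be a smooth complete intersection of dimension $n\ge1$ and degrees $2\le d_1\le\dots\le d_r$. Put
\[
\delta=\prod_i d_i,\qquad m=\sum_i(d_i-1),\qquad \iota=n+1-m .
\]
Then $c_1(X)=\iota h$, where $h$ is the hyperplane class.

\begin{hyp}\label{hyp1}
{\bf (Fano)} $\iota\ge1$.
\end{hyp}

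\begin{hyp}\label{hyp2}
{\bf (Not an intersection of quadrics)} $d_r\ge3$.
\end{hyp}

These are in force from Section \ref{sec2} on. They imply $2\le m\le n$, so $X$ is simply connected. Its integral cohomology is torsion free. We scale the Fubini--Study form $\omega$ so that $[\omega]=c_1(X)$.

For $\kk=\Z$, $\Q$ or $\Fp$, quantum cohomology is taken over $\kk[q^{\pm1}]$, where $|q|=2$ and a curve in class $B$ has weight $q^{c_1(B)}$. We write $Q=q^\iota$. Setting $q=1$ gives a $\Z/2$-graded Frobenius algebra $A=A_\kk$. The generators of $H^*(B\Z_p;\Fp)$ are $t$ and $\theta$, of degrees $2$ and $1$. Here $\Z_p$ is the cyclic group of order $p$.

If a Hamiltonian diffeomorphism $\phi$ has isolated fixed points and $\kk$ is a field, the homological count of fixed points is
\[
N(\phi;\kk)=\sum_{y\in{\rm Fix}(\phi)}\dim HF^{\rm loc}(\phi,y;\kk)\ \ge\ \dim H^*(X;\kk).
\]
For nondegenerate $\phi$ it is the number of fixed points.

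\subsection{The Hofer--Zehnder conjecture}

\begin{thma}\label{thma}
Assume Hypotheses \ref{hyp1} and \ref{hyp2}. If a Hamiltonian diffeomorphism $\phi$ of $X$ has isolated fixed points and
\[
N(\phi;\Q)>\dim H^*(X;\Q),
\]
then $\phi$ has infinitely many periodic points.
\end{thma}

Projective spaces and quadrics are covered by \cite{Sh22}. When $\iota\le0$, every Hamiltonian diffeomorphism has infinitely many periodic points \cite{Gi,He,GG12}. Hence we obtain the following.

\begin{cor}
The conclusion of Theorem \ref{thma} holds for every smooth projective hypersurface. It also holds for every smooth complete intersection that is not a Fano intersection of two or more quadrics.
\end{cor}

We describe the idea of the proof. Suppose that $\phi$ has finitely many periodic points. For large $k$, the generators of the Floer complex of $\phi^k$ fall into finitely many widely separated clusters, according to their action minus half their degree. A gap between clusters gives a quotient complex $G$. The kernel of $A\to H(G)$ is an ideal $I$, defined over $\Q$. If all these ideals are generated by idempotents, then Shelukhin's argument applies.

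The $\Z_p$-equivariant version of $A\to H(G)$ intertwines the quantum Steenrod operation with the equivariant pants product. We show that its kernel is the saturated submodule $\mc S_p(I)$ generated by the quantum Steenrod powers of elements of $I$. We then compute $\mc S_p(I)$ modulo $t^2$ in two ways.
\begin{enumerate}
\item The clusters are so far apart that they retain a trace of the full rotation symmetry of loops, although the Hamiltonian depends on time. It follows that $\mc S_p(I)$ modulo $t^2$ is the reduction of one rational subspace, independent of $p$.
\item The quantum Steenrod operations on tautological classes are governed by a hypergeometric equation. If $I$ is not generated by an idempotent, then $\mc S_p(I)$ modulo $t^2$ is given by different rational formulas for $p\equiv1$ and for $p\equiv-1\pmod\delta$.
\end{enumerate}
Together, these force $I$ to be generated by an idempotent.

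\begin{rem}
Under our hypotheses $A_\Q$ is never semisimple, by \eqref{ring} below. For $n\ge3$ no bulk deformation is semisimple either, because $X$ is not of Hodge--Tate type \cite{HMT}. So Theorem \ref{thma} cannot be reached by deforming to the semisimple case as in \cite{BX23}.
\end{rem}

\subsection{The Conley conjecture}

The Conley conjecture for a manifold asserts that all its Hamiltonian diffeomorphisms have infinitely many periodic points. It is known when no spherical class has both positive area and positive Chern number \cite{GG19}, a condition that excludes Fano manifolds. Our second result is its nondegenerate form for Fano hypersurfaces.

\begin{thma}\label{thmb}
Assume Hypotheses \ref{hyp1} and \ref{hyp2}. Let $p<d_r$ be a prime that does not divide $\delta$. (For a hypersurface of degree $d\ge3$, any prime factor of $d-1$ will do.)
\begin{enumerate}
\item The mod $p$ quantum Steenrod power of the point class equals the classical one.
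\item If a Hamiltonian diffeomorphism $\phi$ has finitely many periodic points, then some $\phi^{p^k}$ has a fixed point whose integral local Floer cohomology has $p$-torsion. In particular, if all iterates of $\phi$ are nondegenerate, then $\phi$ has infinitely many periodic points.
\end{enumerate}
\end{thma}

Part (1) was known for the cubic surface \cite{SW}. By \cite[Theorem 1.3]{BSWX}, it rules out nontrivial Hamiltonian actions of finite groups of order prime to $p$. This gives a symplectic counterpart of the finiteness of the automorphism group of a hypersurface.

\begin{cor}
A smooth Fano hypersurface of degree at least three has no nontrivial Hamiltonian circle action.
\end{cor}

\subsection{Conjectures about the remaining cases}

For intersections of quadrics, the two rational formulas mentioned above coincide, and our argument gives no contradiction. We also do not know how to remove the torsion alternative from Theorem \ref{thmb}. We expect both restrictions to be unnecessary.

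\begin{conj}
A smooth complete intersection admits a Hamiltonian diffeomorphism with finitely many periodic points only if it is a projective space or a quadric.
\end{conj}

\section{Quantum Steenrod operations of complete intersections}\label{sec2}

\subsection{Quantum Steenrod operations following Seidel--Wilkins}

For a homogeneous class $b\in QH^*(X;\Fp)$, Seidel and Wilkins define an endomorphism $Q\Sigma_b$ of $QH^*(X;\Fp)[t,\theta]$ of degree $p|b|$. It is linear over $q,t,\theta$, additive in $b$, and natural under symplectomorphisms. One has $Q\Sigma_{qb}=q^pQ\Sigma_b$. The quantum Steenrod power is $\QSt(b)=Q\Sigma_b(1)$.

\begin{thm}[{\cite[Section 1]{SW}}]\label{SW}
\hfill
\begin{enumerate}
\item For $b,b'$ of even degree, $Q\Sigma_bQ\Sigma_{b'}=Q\Sigma_{b*b'}$.
\item For $b\in H^*(X;\Fp)$, the operator $Q\Sigma_b$ is polynomial in $Q$. At $Q=0$ it is the cup product with the classical power $\St(b)$. At $t=\theta=0$ it is quantum multiplication by $b^{*p}$.
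\item $Q\Sigma_b$ commutes with $tQ\partial_Q+h*$.
\end{enumerate}
\end{thm}

In these conventions $\St(h)=h^p-t^{p-1}h$.

\subsection{Tautological classes}

Let $\kk$ be $\Q$, or $\Fp$ with $p\nmid\delta$. There is an orthogonal decomposition
\[
H^*(X;\kk)=V\oplus P .
\]
Here $V$ is the image of $H^*(BU(1))$, with basis $1,h,\dots,h^n$, and $P$ is the primitive middle cohomology. Let $\pi_V$ be the projection to $V$.

The monodromy group $\Gamma$ of the family of all smooth complete intersections of the given degrees acts on $H^*(X)$ through symplectomorphisms. By Lefschetz theory \cite[Chapters 2 and 3]{Vo}, $P$ is spanned by vanishing cycles, and over $\Q$ it is an absolutely irreducible representation of $\Gamma$. The Picard--Lefschetz formula shows that $V$ is the space of invariants. Dually, $P$ is spanned by the classes $\gamma a-a$ with $\gamma\in\Gamma$. Hence $V$ is a subring of quantum cohomology, $P=V^\perp$ is a $V$-module, and $\pi_V$ is $V$-linear.

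By naturality and parity, $Q\Sigma_b$ preserves $V[Q,t]$ for $b\in V$. For odd $p$, the same reasoning shows that $\QSt$ has no terms involving $\theta$ and commutes with $\pi_V$. Setting $q=1$, we regard it as a linear map $A\to A[t]$. It takes a basis of $A$ to a basis of $A\otimes\Fp(t)$, because its part at $Q=0$ is triangular with nonzero diagonal entries.

\begin{defn}
Let $p\nmid\delta$ be odd. For a $\Z/2$-graded subspace $U\subset A_{\Fp}$, put
\[
\mc S_p(U)=A[[t]]\ \cap\ \Fp((t))\cdot\QSt(U).
\]
\end{defn}

This is a direct summand of $A[[t]]$ of rank $\dim U$, and
\begin{equation}\label{proj}
\pi_V\mc S_p(U)\subset\mc S_p(\pi_VU).
\end{equation}
If $U$ is an ideal, then $\mc S_p(U)$ is preserved by all $Q\Sigma_b$. It is thus a quantum version of the Steenrod ideals of \cite{Xu}.

Set $x=h$ if $\iota\ge2$, and $x=h+(\prod_i d_i!)Q$ if $\iota=1$. Powers of $x$ are always quantum powers, and powers of $h$ are cup powers. Let
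\[
\nabla=tQ\partial_Q+x*,\qquad v_a=\nabla^a1 .
\]
The elements $v_0,\dots,v_n$ form a basis of $V[Q,t]$ over $\kk[Q,t]$, and $v_a\equiv x^a \pmod t$. Let
\[
0<\alpha_1\le\dots\le\alpha_m<1
\]
be the numbers $l/d_i$, for $1\le i\le r$ and $0<l<d_i$, listed with multiplicity. Put $c=\prod_i d_i^{d_i}$.

\begin{thm}[Givental {\cite[Sections 9 and 10]{Giv}}]\label{givental}
One has
\[
\nabla^{n+1}1=cQ\prod_{b=1}^m(\nabla+\alpha_bt)\,1 .
\]
\end{thm}

This identity has integer coefficients, so it also holds modulo $p$. At $t=0$ it gives
\begin{equation}\label{ring}
V[Q]=\kk[Q,x]\big/\big(x^m(x^\iota-cQ)\big).
\end{equation}

The map $H^*(BU(1))\to V[Q,t]$ that sends the $a$-th power of the generator to $v_a$ plays the role of the equivariant quantum Kirwan map. The next lemma is its intertwining property. It is an instance of Lee's $p$-curvature conjecture \cite{Lee} (see also \cite{Ch,Re,Se26}), and the proof is the usual uniqueness argument from covariant constancy.

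\begin{lemma}\label{pcurv}
Let $p\nmid\delta$. On $V[Q,t]$ one has $Q\Sigma_x=\nabla^p-t^{p-1}\nabla$.
\end{lemma}

\begin{proof}
Both sides are linear over $\Fp[Q,t]$, have degree $2p$, and commute with $\nabla$. They agree at $Q=0$ and at $t=0$. Suppose that their difference is nonzero, with lowest order term $Q^lT$, where $l\ge1$. Commutation with $\nabla$ gives
\[
ltT+[h\cup,T]=0 .
\]
The operator $[h\cup,\cdot\,]$ is nilpotent, so $p$ divides $l$ and $T$ commutes with $h\cup$. Thus $T$ is the cup product with an element of $V[t]$, and this element is divisible by $t$. Then $Q^lT$ has degree at least $2\iota p+2>2p$, a contradiction.
\end{proof}

\subsection{Truncated hypergeometric series}\label{sec23}

We now use polynomial solutions of the hypergeometric equation modulo $p$, a device familiar from the work of Dwork \cite{Dw}.

Fix $p\nmid\delta$ and $1\le j\le m$. Let $\rho_1\le\dots\le\rho_m$ be the roots modulo $p$ of
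\[
R(s)=c\prod_{b=1}^m(s+\alpha_b),
\]
represented in $\{0,\dots,p-1\}$ and listed with multiplicity. Put
\[
W=\Fp[\eta]/(\eta^j),\qquad z=Q/t^\iota,\qquad D=Q\partial_Q+\eta .
\]
Define $\Phi=\sum_{l=0}^{p-1}\Phi_lz^l\in W[z]$ by
\[
\Phi_0=1,\qquad \Phi_{l+1}=\frac{R(l+\eta)}{(l+1+\eta)^{n+1}}\,\Phi_l\quad(0\le l<p-1).
\]
Then $\Phi_l$ is a unit times $\eta^{\#\{b\,:\,\rho_b<l\}}$. In particular $R(p-1+\eta)\Phi_{p-1}$ is divisible by $\eta^m$, and so vanishes. Also $\eta^{n+1}=0$. It follows that
\[
D^{n+1}\Phi=zR(D)\Phi .
\]
By Theorem \ref{givental}, the $\Fp[Q,t]$-linear map
\[
\chi_j:V[Q,t]\to W[Q,t^{\pm1}],\qquad \chi_j(v_a)=t^aD^a\Phi\quad(0\le a\le n),
\]
satisfies $\chi_j\nabla=tD\chi_j$. Lemma \ref{pcurv} then gives
\begin{equation}\label{chi}
\chi_j\circ Q\Sigma_x=t^p(\eta^p-\eta)\,\chi_j .
\end{equation}

\begin{prop}\label{jet}
Let $p\nmid\delta$ be odd, and set $q=1$. Every element $\sum_{a=0}^n c_a(t)v_a$ of $\mc S_p(x^jV)$ satisfies
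\[
c_{j-1}'(0)=-(\rho_1+\dots+\rho_j)\,c_j(0).
\]
\end{prop}

\begin{proof}
Let $\Lambda\subset W((z^{-1}))$ be the free $\Fp[[z^{-1}]]$-module with basis $u_b=z^{\rho_b}\eta^{b-1}$, $1\le b\le j$. It is preserved by $D$, because
\[
Du_b=\rho_bu_b+z^{\rho_b-\rho_{b+1}}u_{b+1}\quad(b<j),\qquad Du_j=\rho_ju_j .
\]
On $\Lambda/z^{-1}\Lambda$, the operator $D$ has one Jordan block for each distinct value among $\rho_1,\dots,\rho_j$.

The power $\eta^{b-1}$ can occur in $\Phi_l$ only if $l\le\rho_b$, so $\Phi\in\Lambda$. If $b$ is the first index with a given value of $\rho_b$, then $\eta^{b-1}$ does occur in $\Phi_{\rho_b}$. Hence $\Phi$ is a cyclic vector for $D$ on $\Lambda/z^{-1}\Lambda$. Therefore $\Phi,D\Phi,\dots,D^{j-1}\Phi$ is a basis of $\Lambda$. In this basis, the coefficient of $D^{j-1}\Phi$ in $D^j\Phi$ is congruent modulo $z^{-1}$ to the trace $\rho_1+\dots+\rho_j$.

Now set $q=1$, so that $z^{-1}=t^\iota$. For $v\in V$ we have $\QSt(x^jv)=Q\Sigma_x^j\,\QSt(v)$. By \eqref{chi}, $\chi_j$ therefore vanishes on $\mc S_p(x^jV)$. Thus
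\[
\sum_a c_a(t)\,t^aD^a\Phi=0 .
\]
Taking the coefficient of $D^{j-1}\Phi$ gives
\[
c_{j-1}(t)\,t^{j-1}+(\rho_1+\dots+\rho_j)\,c_j(t)\,t^j\equiv0\pmod{t^{j+1}} .\qedhere
\]
\end{proof}

The list $(\alpha_b)$ is symmetric under $\alpha\mapsto1-\alpha$. So one finds $\rho_b=\alpha_b(p-1)$ if $p\equiv1\pmod\delta$, and $\rho_b=\alpha_b(p+1)-1$ if $p\equiv-1\pmod\delta$. In $\Fp$ this reads
\begin{equation}\label{roots}
\rho_b=\begin{cases}-\alpha_b,& p\equiv1\pmod\delta,\\ \alpha_b-1,& p\equiv-1\pmod\delta.\end{cases}
\end{equation}

\section{Steenrod ideals from Hamiltonian dynamics}\label{sec3}

In Sections \ref{sec3}--\ref{sec5}, $H$ is a $1$-periodic Hamiltonian whose time-one map $\phi$ has finitely many periodic points. We write $H^{\#k}_s=kH_{ks}$ and $\bar H_s=-H_{-s}$.

\subsection{The level of an orbit}

We use Floer cohomology, with the conventions of \cite[Section 2]{BSWX}. A capped orbit $y$ has an action $\mc A(y)$ and a mean index $\Delta(y)$. If it is nondegenerate, it has a degree $|y|$ with $0\le|y|-\Delta(y)\le2n$; see \cite{SZ}. The differential raises action and degree. Multiplication by $q$ adds $1$ to the action and $2$ to the degree and to the mean index. Hence the {\bf level} and the {\bf mean level}
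\[
\nu(y)=\mc A(y)-\tfrac12|y|,\qquad \bar\nu(y)=\mc A(y)-\tfrac12\Delta(y)
\]
do not depend on the capping, and they differ by at most $n$. The mean level is the augmented action of Ginzburg--G\"urel \cite{GG09}. It is homogeneous under iteration, so the set
\[
\mc L=\{\bar\nu(y)/k\ :\ k\ge1,\ y\text{ a $1$-periodic orbit of }H^{\#k}\}
\]
is finite.

We denote by $K_k$ any nondegenerate perturbation of $H^{\#k}$ that is small enough for the following to hold: $|K_k-H^{\#k}|\le1$, and all its orbits have mean level within $1$ of $k\mc L$. Unless stated otherwise we set $q=1$. The Floer complex $C_k=CF(K_k)$ is then a finitely generated $\Z/2$-graded complex, and the PSS map \cite{PSS} identifies its cohomology with $A$.

Fix $\lambda\in\mathbb R\setminus\mc L$. Let $F_k\subset C_k$ be the span of the orbits of level greater than $k\lambda$, and let $G_k=C_k/F_k$. The levels avoid an interval around $k\lambda$ whose length grows linearly in $k$. We will use the following consequence repeatedly.

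\medskip
\noindent{\bf Gap principle.} {\it Consider maps $C_k\to C_{k'}$ for which $|k-k'|$, the degree, and the loss of action are bounded independently of $k$. For large $k$, such maps send $F_k$ into $F_{k'}$.}
\medskip

\begin{lemma}\label{ideal}
For large $k$, $F_k$ is a subcomplex. The cohomologies $H(F_k)$ and $H(G_k)$, and the subspace
\[
I_\lambda(H;\kk)=\ker\big(A_\kk\to H(G_k)\big)={\rm im}\big(H(F_k)\to A_\kk\big),
\]
do not depend on $k$ or on $K_k$. This subspace is a $\Z/2$-graded ideal. Over a field,
\begin{equation}\label{dual}
I_{-\lambda}(\bar H;\kk)=I_\lambda(H;\kk)^\perp .
\end{equation}
For large $p$, $I_\lambda(H;\Fp)$ is the reduction of $I_\lambda(H;\Q)$.
\end{lemma}

Here the reduction of a rational subspace means the reduction of its lattice of integral vectors.

\begin{proof}
The gap principle applies to the differential and to the quantum cap product with a class in $H^*(X)$. It also applies to the continuation maps between $C_k$ and $C_{k+1}$ that insert or remove one period of $H$, and to the homotopies showing that these maps are inverse to each other. Indeed, their loss of action is bounded in terms of $\max|H|$. The same holds for a change of $K_k$. This proves the first three assertions.

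The complex of $\bar K_k$ is dual to $C_k$, with $\nu$ replaced by $-\nu-n$, and this duality induces the Poincar\'e pairing on $A$; see \cite{PSS,EP}. The subcomplex at $-\lambda$ is the annihilator of $F_k$, which gives \eqref{dual}. The last assertion holds because one inclusion of finitely generated complexes over $\Z$ computes the ideal for all coefficients.
\end{proof}

\subsection{Equivariant Floer cohomology}

Let $p$ be odd, and let $K$ and $K^{\#p}$ be nondegenerate. The $\Z_p$-equivariant Floer complex is
\[
CF_{eq}(K^{\#p})=CF(K^{\#p};\Fp)[t]\oplus\theta\,CF(K^{\#p};\Fp)[t].
\]
Its differential $d_{eq}$ counts Floer cylinders over Morse flow lines in $S^\infty/\Z_p$. Modulo $t$, it is the cone of an endomorphism of $CF(K^{\#p})$. The equivariant pants product is a chain map of degree zero, linear over $q$ and $t$,
\[
\mc P:C^*\big(\Z_p;CF(K)^{\otimes p}\big)\to CF_{eq}(K^{\#p}).
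\]
We need the following known properties.

\begin{thm}\label{pants}
\hfill
\begin{enumerate}
\item Neither $d_{eq}$ nor $\mc P$ lowers the action.
\item The action-preserving part of $d_{eq}$ connects an orbit only to its own rotations. The action-preserving part of $\mc P$ only connects tensors $y^{\otimes p}$ to the iterate $y^p$. After inverting $t$, it is a quasi-isomorphism for the action-preserving parts of the differentials.
\item After completing in $t$, the equivariant PSS map identifies the cohomology of $CF_{eq}(K^{\#p})$ with $A[[t]]\oplus\theta A[[t]]$. For a homogeneous cocycle $\xi$, it takes $\mc P(\xi^{\otimes p})$ to $\QSt[\xi]$ and $\mc P(\theta\xi^{\otimes p})$ to $\theta\QSt[\xi]$.
\end{enumerate}
\end{thm}

Parts (1) and (2) are due to Seidel \cite{Se15} for $p=2$ and to Shelukhin--Zhao \cite{ShZ} for odd $p$; the monotone case is in \cite{Sh22}. Part (3) is due to Wilkins \cite{Wi} for $p=2$; for odd $p$ see \cite{BX26} and \cite[Section 2 and Appendix A]{BSWX}. By (1), a term containing $t^l$ raises the level by at least $l-1$. So only finitely many powers of $t$ occur in $d_{eq}$ and $\mc P$.

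\subsection{The equivariant kernel}

Let $p\nmid\delta$ be odd and let $k$ be large. Choose $K=K_k$ so that $K^{\#p}$ can serve as $K_{pk}$. Let $\mc F\subset CF_{eq}(K^{\#p})$ be spanned by the orbits in $F_{pk}$. It is a subcomplex by the gap principle. Let $\mc G$ be the quotient. Write $I=I_\lambda(H;\Fp)$ and $\mc S=\mc S_p(I)$.

\begin{prop}\label{kernel}
Over $\Fp[[t]]$, the modules $H(\mc F)$ and $H(\mc G)$ are free, and
\[
\ker\big(A[[t]]\oplus\theta A[[t]]\to H(\mc G)\big)=\mc S\oplus\theta\mc S .
\]
Moreover, $\mc S$ reduces to $I$ modulo $t$. The image of $H(\mc F/t^2)$ in $(A[t]\oplus\theta A[t])/t^2$ is $(\mc S\oplus\theta\mc S)/t^2$.
\end{prop}

\begin{proof}
By Theorem \ref{pants}(1), $\mc P$ restricts to a map $C^*(\Z_p;F_k^{\otimes p})\to\mc F$. Since the mean level is homogeneous, an orbit $y$ lies in $F_k$ if and only if $y^p$ lies in $F_{pk}$. By Theorem \ref{pants}(2), the action-preserving part of the restriction is then a direct summand of the action-preserving part of $\mc P$. So it is a quasi-isomorphism after inverting $t$.

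Restore the variable $q$ for a moment. Over $\Fp(t)((q))$ the action filtration is discrete and complete, so the restriction of $\mc P$ is itself a quasi-isomorphism over this field. All matrix entries are homogeneous elements of $\Fp[q^{\pm1},t]$. Hence it is also a quasi-isomorphism over $\Fp(t)$ at $q=1$.

After inverting $t$, the cohomology of $C^*(\Z_p;F_k^{\otimes p})$ has a basis $\xi^{\otimes p},\theta\xi^{\otimes p}$, where $\xi$ runs through cocycles representing a homogeneous basis of $H(F_k)$; see \cite{ShZ}. Thus $H(\mc F)$ has rank $2\dim H(F_k)$. By Theorem \ref{pants}(3), its image is spanned over $\Fp((t))$ by $\QSt(I)$ and $\theta\QSt(I)$, and so has rank $2\dim I$. The long exact sequences then give
\[
{\rm rank}\,H(\mc G)=2\big(\dim A+\dim H(F_k)-2\dim I\big)=2\dim H(G_k).
\]
On the other hand, Lemma \ref{ideal} gives
\[
\dim H(\mc F/t)\le2\dim H(F_{pk})=2\dim H(F_k),
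\]
and likewise $\dim H(\mc G/t)\le2\dim H(G_k)$. By the universal coefficient theorem, $H(\mc F)$ and $H(\mc G)$ have no torsion.

Since $H(\mc G)$ is torsion free, the kernel in the statement is saturated. It therefore equals $\mc S\oplus\theta\mc S$. Since $H(\mc F)$ is torsion free, $H(\mc F/t^2)=H(\mc F)/t^2$, which gives the last assertion. Finally, the constant term of a cocycle in $\mc F$ is a cocycle in $F_{pk}$. So $\mc S/t\subset I$, and the dimensions agree.
\end{proof}

\section{An approximate circle action}\label{sec4}

Proposition \ref{kernel} treats each prime separately. To compare different primes we use $S^1$-equivariant Floer theory over the first approximation $S^2$ of $BS^1$.

\subsection{Floer cohomology of families}

A {\bf family} ${\bf B}=(B,E,\mf a)$ consists of the following data:
\begin{itemize}
\item a closed oriented manifold $B$ with a Morse--Smale pair;
\item a principal circle bundle $E\to B$ with a connection;
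\item a $1$-form $\mf a$ on $E$ with values in $C^\infty(X)$, whose restriction to the fibre over each critical point is a nondegenerate Hamiltonian.
\end{itemize}
For a Hamiltonian-valued $1$-form on a cylinder, with curvature $\mc R$, we call $\int\max_X|\mc R|$ its {\bf cost}. Let $\kappa({\bf B})$ be the supremum of the costs of $\mf a$ on the cylinders $\gamma^*E$, over all gradient lines $\gamma$ in $B$.

The complex $CF({\bf B})$ is the sum of the Floer complexes of the critical fibres, shifted by the Morse indices. Its differential counts rigid pairs $(\gamma,u)$, where $\gamma$ is a gradient line and $u:\gamma^*E\to X$ solves Floer's equation for $\mf a$. The almost complex structures form a generic family parametrized by $E$. This is the usual family Floer complex \cite{Hu}, which also underlies $S^1$-equivariant Floer theory \cite{Vi,BO}. We recall its functoriality, together with the action estimates that we need.

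\begin{prop}\label{family}
The differential of $CF({\bf B})$ lowers the action by at most $\kappa({\bf B})$. The PSS map identifies its cohomology with $H^*(B)\otimes A$.

Let ${\bf B}'=(B',g^*E,\mf a')$ be a second family, where $g:B'\to B$ is smooth. Let $\mf b$ be a $1$-form on $g^*E\times[0,1]$ that interpolates between $g^*\mf a$ and $\mf a'$, with cost at most $\kappa$ on the cylinder over each point of $B'$. Then there are chain maps
\[
CF({\bf B})\to CF({\bf B}'),\qquad CF({\bf B}')\to CF({\bf B})
\]
that induce the pullback $g^*\otimes1$ and the Gysin map $g_!\otimes1$. They lower the action by at most $\kappa({\bf B})+\kappa+\kappa({\bf B}')+1$.
\end{prop}

\begin{proof}
The first chain map counts triples $(\gamma,\gamma',u)$. Here $\gamma$ is a gradient ray in $B$ that leaves the input critical point, $\gamma'$ is a gradient ray in $B'$ that converges to the output critical point, and $\gamma(0)=g(\gamma'(0))$. The map $u$ solves Floer's equation on the concatenation of the three cylinders over $\gamma$, $\{\gamma'(0)\}\times[0,1]$ and $\gamma'$. These carry the forms $\mf a$, $\mf b$ and $\mf a'$. We reparametrize the paths to be stationary near the junctions, which does not change the costs. The second chain map is defined with the three pieces in the opposite order. For the PSS map, the first two pieces are replaced by a disc that fills the fibre, and by a gradient ray in $B\times X$ that ends at the base point and the image of the centre.

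Since $X$ is monotone, sphere bubbling lowers the index by at least two. It therefore does not occur in generic moduli spaces of dimension at most one, and the standard compactness and gluing theorems apply \cite{PSS,MS}. The PSS map is a quasi-isomorphism, because it is the ordinary PSS map on the graded pieces of the filtration by Morse index in $B$. The two chain maps commute with the PSS maps up to homotopy. To see this, one glues, shrinks the finite gradient segment to length zero, and uses that the space of extensions of a $1$-form over the disc is convex.

By the energy identity, the loss of action along a solution is at most the cost of its cylinder. The additional $1$ accounts for the small perturbations used for transversality.
\end{proof}

The level of a generator of $CF({\bf B})$ is defined to be the level of the underlying orbit.

\subsection{A curvature estimate}

Let $\beta:[0,\infty)\to[0,1]$ be smooth and nondecreasing, equal to $0$ near $0$ and to $1$ on $[1,\infty)$. Define a $1$-form on $\C$ by
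\[
\mf a_H=\beta(|\zeta|)\,H_{\arg\zeta/2\pi}\,\frac{d\arg\zeta}{2\pi}.
\]
Its curvature is $H\,d\beta\wedge d\arg\zeta/2\pi$. For $\epsilon\le1$, its pullback by $\vartheta\mapsto e^{ik\vartheta}/\epsilon$ is the Hamiltonian $H^{\#k}$. Put $\|H\|=\max|H|$.

\begin{lemma}\label{cost}
Let $g_0,g_1$ be nonzero polynomials in $e^{i\vartheta}$ of degree at most $3$. Suppose that every exponent in $g_0$ is smaller than every exponent in $g_1$. For $k\in\Z$, define $f:[0,1]\times S^1\to\C$ by
\[
f=e^{ik\vartheta}g,\qquad g(s,\vartheta)=(1-s)\frac{g_0(\vartheta)}{\epsilon_0}+s\frac{g_1(\vartheta)}{\epsilon_1}.
\]
If $\epsilon_0,\epsilon_1>0$ are small enough, then $f^*\mf a_H$ has cost at most $7\|H\|$. The required smallness depends on $k$, and is uniform for $(g_0,g_1)$ in a compact set of such pairs.
\end{lemma}

\begin{proof}
Since $d\arg f=k\,d\vartheta+d\arg g$, the cost is at most $\|H\|(T_1+T_2)$, where
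\[
T_1=\frac{|k|}{2\pi}\int\big|d\beta(|g|)\wedge d\vartheta\big|,\qquad T_2=\frac1{2\pi}\int\big|d\beta(|g|)\wedge d\arg g\big| .
\]

For fixed $\vartheta$, the function $|g|$ is convex in $s$, so $\beta(|g|)$ has total variation at most $2$. The variation is zero unless the segment $[g_0(\vartheta),g_1(\vartheta)]$ comes within $\max(\epsilon_0,\epsilon_1)$ of the origin. The product $g_1\bar g_0$ has only positive frequencies, so ${\rm Im}(g_1\bar g_0)$ is a nonzero trigonometric polynomial. Hence the segment contains the origin for only finitely many $\vartheta$. The measure of the set of $\vartheta$ for which it comes within $\epsilon$ of the origin therefore decreases to zero with $\epsilon$. This measure is upper semicontinuous in $(g_0,g_1)$, so by Dini's theorem the convergence is uniform on compact sets. Thus $T_1\le1$ for small $\epsilon_0,\epsilon_1$.

The form $d\beta\wedge d\arg\zeta/2\pi$ has total mass one. By the area formula, it suffices to show that almost every $\zeta\in\C$ has at most $6$ preimages under $g$. If $g(s,\vartheta)=\zeta$, then $\vartheta$ is a zero of
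\[
{\rm Im}\big((g_1/\epsilon_1-\zeta)\,\overline{(g_0/\epsilon_0-\zeta)}\big).
\]
This is a trigonometric polynomial of degree at most $3$. It is real affine in $\zeta$ and nonzero for $\zeta=0$. So for almost every $\zeta$ it is nonzero and has at most $6$ zeros. If $\zeta$ is a regular value of $g$, each zero gives at most one value of $s$.
\end{proof}

\subsection{Independence of the prime}

\begin{prop}\label{rational}
There is a subspace $\mc J_\Q\subset A_\Q[t]/t^2$ whose reduction modulo $p$ equals $\mc S_p(I_\lambda(H;\Fp))/t^2$ for all large $p$. Its image in $A_\Q$ is $I_\lambda(H;\Q)$.
\end{prop}

\begin{proof}
{\it Step 1: families over $S^2$.} Let $S^3\to S^2$ be the Hopf bundle, with coordinates $(w_0,w_1)$. Give $S^2$ the height function, whose gradient lines are the meridians. Let $\sigma:S^3\to[0,1]$ be a smooth nondecreasing function of $|w_1|$, equal to $0$ near $w_1=0$ and to $1$ near $w_0=0$. Put
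\[
f_k(w)=(1-\sigma)\Big(\frac{w_0}{|w_0|}\Big)^{k}+\sigma\Big(\frac{w_1}{|w_1|}\Big)^{k+1},\qquad \mf a_k=(f_k/\epsilon_k)^*\mf a_H .
\]
Each $f_k$ enters only finitely many applications of Lemma \ref{cost} below, each over a compact parameter space. We choose $\epsilon_k$ small enough for all of them.

Over the two poles, $\mf a_k$ restricts to $H^{\#k}$ and $H^{\#(k+1)}$. After a small perturbation we obtain a family ${\bf B}_k$ with
\[
CF({\bf B}_k)=C_k\oplus tC_{k+1}.
\]
Along a meridian we may keep the arguments of $w_0$ and $w_1$ constant. Then $f_k/\epsilon_k$ has the form considered in Lemma \ref{cost}, with $s=\sigma$. So $\kappa({\bf B}_k)\le7\|H\|+1$. By the gap principle, $F_k\oplus tF_{k+1}$ is a subcomplex for large $k$. Let
\[
\mc J_k(\kk)\subset H^*(S^2)\otimes A_\kk=A_\kk[t]/t^2
\]
be the image of its cohomology.

{\it Step 2: independence of $k$.} Interpolate linearly between $f_k/\epsilon_k$ and $f_{k+2}/\epsilon_{k+2}$. On each fibre, the first function has frequencies in $\{k,k+1\}$ and the second in $\{k+2,k+3\}$, and neither vanishes identically. So Lemma \ref{cost} bounds the cost independently of $k$. Apply Proposition \ref{family} to the identity map of $S^2$. Both chain maps preserve the subcomplexes, by the gap principle. Hence
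\[
\mc J_k(\kk)=\mc J_{k+2}(\kk)
\]
for all $k\ge k_0$, where $k_0$ does not depend on $\kk$.

Let $\mc J_\kk$ be the common value for large odd $k$. It is computed by one inclusion of finitely generated complexes over $\Z$. Therefore $\mc J_{\Fp}$ is the reduction of $\mc J_\Q$ for large $p$.

{\it Step 3: comparison with $\Z_p$.} Fix an odd prime $p\nmid\delta$ and a large even number $k$. Let $L=S^3/\Z_p$, with its projection $g:L\to S^2$. The pullback of the Hopf bundle is $S^3\times_{\Z_p}S^1$, and the function $e^{ipk\vartheta}$ is well defined on it. The pullback of $\mf a_H$ by $e^{ipk\vartheta}/\epsilon$ is the flat form given by the $\Z_p$-invariant Hamiltonian $H^{\#pk}$. Replace this Hamiltonian by the nearby $K^{\#p}$ of Proposition \ref{kernel}. This gives a family ${\bf L}$ with $\kappa({\bf L})=0$.

The manifold $L$ is the $3$-skeleton of $S^\infty/\Z_p$. By the definition of the equivariant complex,
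\[
CF({\bf L};\Fp)=CF_{eq}(K^{\#p})/t^2,
\]
and the PSS map of the family is the equivariant PSS map. By Proposition \ref{kernel}, the subcomplex $\mc F/t^2$ has image $(\mc S\oplus\theta\mc S)/t^2$ in $H^*(L)\otimes A$.

Interpolate linearly between $e^{ipk\vartheta}/\epsilon$ and the pullback of $f_{pk+1}/\epsilon_{pk+1}$. On each fibre the frequencies lie in $\{pk\}$ and $\{pk+1,pk+2\}$ respectively, so Lemma \ref{cost} applies again. By Proposition \ref{family} and the gap principle,
\[
g^*\mc J_{\Fp}\subset(\mc S\oplus\theta\mc S)/t^2,\qquad g_!\big((\mc S\oplus\theta\mc S)/t^2\big)\subset\mc J_{\Fp}.
\]
Since $g^*t=t$, the first inclusion gives $\mc J_{\Fp}\subset\mc S/t^2$. A fibre of $g$ generates $H_1(L)$, so $g_!\theta$ is a nonzero constant. The second inclusion therefore gives $\mc S/t^2\subset\mc J_{\Fp}$.

The last assertion of the proposition holds modulo all large primes by Proposition \ref{kernel}, and hence over $\Q$.
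\end{proof}

\section{Proof of Theorem \ref{thma}}\label{sec5}

\subsection{The ideals are generated by idempotents}

\begin{prop}\label{idem}
For every $\lambda\notin\mc L$, the ideal $I=I_\lambda(H;\Q)$ is generated by an idempotent.
\end{prop}

\begin{proof}
By \eqref{ring}, there is an idempotent $e\in V$ with
\[
eV\cong\Q[x]/(x^m),\qquad (1-e)V=x^mV\cong\Q[x]/(x^\iota-c).
\]
The space $\pi_V(eI)$ is an ideal of $eV$. So it equals $x^jeV$ for some $0\le j\le m$.

We claim that $j=0$ or $j=m$. Suppose that $0<j<m$. By Proposition \ref{rational}, there is $w\in\mc J_\Q$ with $\pi_Vw\equiv x^je\pmod t$. Write
\[
\pi_Vw=\sum_{a=0}^n(c_a+tc_a')\,v_a,\qquad c_a,c_a'\in\Q .
\]
Since $x^je-x^j$ lies in the span of $x^m,\dots,x^n$, we have $c_j=1$. We also have $\pi_VI\subset x^jV$. By Proposition \ref{rational} and \eqref{proj}, the reduction of $\pi_Vw$ lies in $\mc S_p(x^jV)/t^2$ for all large $p$. Proposition \ref{jet} gives
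\[
c'_{j-1}\equiv-(\rho_1+\dots+\rho_j)\pmod p .
\]
There are infinitely many primes in each of the classes $\pm1$ modulo $\delta$. So \eqref{roots} yields two equalities of rational numbers,
\[
\sum_{b=1}^j\alpha_b=c'_{j-1}=\sum_{b=1}^j(1-\alpha_b).
\]
Thus $\sum_{b\le j}(1-2\alpha_b)=0$. But the sequence $(1-2\alpha_b)_{b=1}^m$ is nonincreasing and has sum zero, and its first term $1-2/d_r$ is positive by Hypothesis \ref{hyp2}. So its partial sums are positive for $0<j<m$. This contradiction proves the claim. By \eqref{dual}, the claim also holds for $I^\perp$, which is the annihilator of $I$.

Next note that no nonzero ideal of $A$ is contained in $P$. Indeed, integration over $X$ vanishes on $P$, while the Frobenius pairing is nondegenerate. Also, by Schur's lemma $x$ acts on $P$ by a scalar. Hence the nilpotent element $xe$ kills $P$.

If $j=m$, then $eI\subset P$, and so $eI=0$.

If $j=0$, then $I$ contains $e+a$ for some $a\in P$. It therefore contains $xe(e+a)=xe$. So $x$ kills $eI^\perp$. Since $m\ge2$, this implies $\pi_V(eI^\perp)\ne eV$. The claim for $I^\perp$ now gives $\pi_V(eI^\perp)=0$, and so $eI^\perp=0$. Hence $eI=eA$.

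Finally, consider the nilradical of $(1-e)A$. It is $\Gamma$-invariant, so it is the sum of its intersections with $V$ and with $P$. The first intersection is zero, because $(1-e)V$ is reduced. So the nilradical is an ideal contained in $P$, and it vanishes. Thus $(1-e)A$ is a product of fields, and $(1-e)I$ is generated by an idempotent.
\end{proof}

\subsection{Bounded boundary depth}

Write $HF^{>a}(K)$ for the cohomology of the subcomplex of action greater than $a$, with the variable $q$ restored. The boundary depth of $K$ is the length of its longest finite bar. Equivalently, it is the infimum of those $b$ such that, for every $a$, each class in $HF^{>a}(K)$ that vanishes in $HF(K)$ already vanishes in $HF^{>a-b}(K)$. It extends by continuity to degenerate Hamiltonians.

The next argument is that of Kislev--Shelukhin \cite{KS} and Shelukhin \cite{Sh22}, with Proposition \ref{idem} in place of semisimplicity. It uses the filtered pants products
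\[
HF^{>a}(K)\otimes HF^{>a'}(K')\to HF^{>a+a'}(K\#K').
\]
Up to arbitrarily small losses of action, these are associative, unital and compatible with the quantum product. Moreover, $HF^{>a}(0)$ injects into quantum cohomology.

\begin{prop}\label{depth}
For every large prime $p$, the boundary depths of $\phi^k$ over $\Fp$ are bounded independently of $k$.
\end{prop}

\begin{proof}
Let $e_1,\dots,e_s$ be the primitive idempotents of $A_\Q$. The ideals $I_\lambda(H;\Q)$ decrease from $A_\Q$ to $0$ as $\lambda$ increases, and they change only at points of $\mc L$. By Proposition \ref{idem} and \eqref{dual}, for each $i$ there is $\lambda_i\in\mc L$ such that
\[
e_i\in I_\lambda(H)\ \text{ for }\lambda<\lambda_i,\qquad e_i\in I_{-\lambda}(\bar H)\ \text{ for }\lambda>\lambda_i .
\]
Only finitely many ideals are involved, so the same holds over $\Fp$ for large $p$. In degree zero, the level equals the action. So for large $k$ the idempotent $e_i$ is represented by classes
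\[
u_i\in HF^{>k\lambda_i-C}(K_k),\qquad \bar u_i\in HF^{>-k\lambda_i-C}(\bar K_k),
\]
where $C=n+2$.

Let $\xi\in HF^{>a}(K_k)$ vanish in $HF(K_k)$. The product $\bar u_i\xi\in HF^{>a-k\lambda_i-C}(0)$ vanishes in quantum cohomology, so it is zero. Similarly $u_i\bar u_i=e_i$ in $HF^{>-2C}(0)$. Hence
\[
\xi=\sum_i e_i\xi=\sum_iu_i(\bar u_i\xi)=0\quad\text{in }HF^{>a-2C-1}(K_k).\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof}

Fix a large prime $p$. Let $\beta_{\rm tot}(\phi^k)$ be the sum of the lengths of the finite bars of $\phi^k$ over $\Fp$, counted up to multiplication by $q$. We use three known facts.
\begin{enumerate}
\item The map $\phi^k$ has exactly $\frac12\big(N(\phi^k;\Fp)-\dim H^*(X;\Fp)\big)$ finite bars, and all of them have positive length \cite{Sh22}.
\item One has $\beta_{\rm tot}(\phi^{pk})\ge p\,\beta_{\rm tot}(\phi^k)$ \cite[Theorem D]{Sh22}.
\item The numbers $N(\phi^k;\Fp)$ are bounded in $k$, because $\phi$ has finitely many periodic points \cite{GG10}.
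\end{enumerate}
By (1), (3) and Proposition \ref{depth}, the sequence $\beta_{\rm tot}(\phi^k)$ is bounded. By (2), this forces $\beta_{\rm tot}(\phi)=0$. Now (1) gives
\[
N(\phi;\Q)\le N(\phi;\Fp)=\dim H^*(X;\Fp)=\dim H^*(X;\Q).
\]
This holds for every $\phi$ with finitely many periodic points, which proves Theorem \ref{thma}.

\section{Proof of Theorem \ref{thmb}}

Let $p<d_r$ be a prime that does not divide $\delta$. Then $p$ divides $d_r!$, so $x=h$. The number $p/d_r$ is one of the $\alpha_b$, so $\rho_1=0$. Thus the series of Section \ref{sec23} satisfies
\[
\Phi\equiv1\pmod\eta .
\]

\begin{lemma}\label{flat}
One has $h*\pt=0$ over $\Fp$.
\end{lemma}

\begin{proof}
Let $b_a$ be the coefficient of $1$ in $h*h^a$. It is the pairing of $h*\pt\in V[Q]$ with $h^a$, so we must show that all $b_a$ vanish. For degree reasons, $b_a=0$ unless $a+1=\iota l$ for some $l\ge1$. In that case the divisor axiom gives
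\[
b_a=l\,\langle h^a,\pt\rangle_l\,Q^l .
\]
The two-point invariant here is an integer, because $X$ is monotone \cite[Section 7.1]{MS}. Suppose that some $b_a$ is nonzero, and take the smallest corresponding $l$. Then $p\nmid l$.

Put $g_a=\chi_1(h^a)$, so that $g_0=1$ and $g_{n+1}=0$. The identity $\chi_1\nabla=tQ\partial_Q\chi_1$ gives
\[
g_{a+1}=tQ\partial_Qg_a-b_a-Q\cdot\big(\text{an $\Fp[Q]$-linear combination of }g_1,\dots,g_a\big).
\]
By induction on $a$, all $g_a$ with $a\ge1$ are divisible by $Q^l$. Modulo $Q^{l+1}$ the recursion becomes $g_{a+1}\equiv ltg_a-b_a$ for $a\ge1$, with $g_1=b_0=0$. Hence
\[
0=g_{n+1}\equiv-(lt)^{n+1-\iota l}\,b_{\iota l-1}\not\equiv0\pmod{Q^{l+1}},
\]
a contradiction.
\end{proof}

We now prove (1). The operator $Q\Sigma_h$ kills $\pt$, by Lemmas \ref{pcurv} and \ref{flat}. It also kills $\QSt(\pt)$, because $Q\Sigma_h\QSt(\pt)=\QSt(h*\pt)$. At $Q=0$ it is the cup product with $h^p-t^{p-1}h$, which has rank $n$ on $V[t]$. So its kernel on $V[Q,t]$ has rank at most one, and
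\[
\QSt(\pt)=f\cdot\pt,\qquad f\in\Fp[Q,t].
\]
By \eqref{ring}, the annihilator of $x$ in $V[Q]$ is generated by $x^n-cQx^{m-1}$. Comparing classical terms, we find $\delta\,\pt=x^n-cQx^{m-1}$. Hence
\[
\delta f\cdot\pt=\big(Q\Sigma_x^{\,n}-cQ^p\,Q\Sigma_x^{\,m-1}\big)1 .
\]
Apply $\chi_m$, and use \eqref{chi} together with $n\ge m$ and $\Phi\equiv1\pmod\eta$. This gives
\[
\delta f\,\chi_m(\pt)=-c\,Q^p\,t^{p(m-1)}(-\eta)^{m-1}.
\]
So $f$ divides $Q^p$ in $\Fp[Q,t^{\pm1}]$, and it is a monomial. At $Q=0$ we have $f\cdot\pt=\St(\pt)\ne0$. Therefore $\QSt(\pt)=\St(\pt)$.

For (2) we use the following result. For $p=2$ and monotone manifolds it goes back to \cite{CGG2,Sh21}.

\begin{thm}[{\cite[Theorem 1.2]{BSWX}}]\label{pr}
Suppose that a Hamiltonian diffeomorphism $\phi$ has finitely many periodic points, and that $N(\phi^{p^k};\Fp)=\dim H^*(X;\Fp)$ for all $k$. Then $\QSt(\pt)\ne\St(\pt)$.
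\end{thm}

Suppose that $\phi$ has finitely many periodic points, and that no local Floer cohomology group of any $\phi^{p^k}$ has $p$-torsion. Theorem \ref{thma}, applied to $\phi^{p^k}$, gives
\[
N(\phi^{p^k};\Fp)=N(\phi^{p^k};\Q)=\dim H^*(X;\Fp)
\]
for all $k$. By Theorem \ref{pr}, this contradicts (1). The local Floer cohomology of a nondegenerate fixed point is $\Z$, so the last sentence of Theorem \ref{thmb} follows as well.

\end{document}
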